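\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\bs}{\par\bigskip}
\newcommand{\ms}{\par\medskip}
\newcommand{\sk}{\par\smallskip}
\newcommand{\bsn}{\par\bigskip\noindent}
\newcommand{\msn}{\par\medskip\noindent}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\id}{{\rm id}}
\newcommand{\len}{{\rm length}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\aaa}{{\mathfrak a}}
\newcommand{\bbb}{{\mathfrak b}}
\newcommand{\nn}{{\mathfrak n}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\qq}{{\mathfrak q}}
\newcommand{\At}{\widetilde{A}}
\newcommand{\It}{\widetilde{I}}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}

\begin{document}
\title[Clifford theorem for Hopf algebra actions]
{Clifford theorem for actions of\\ finite-dimensional Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
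\begin{abstract}
For an arbitrary module algebra $A$ over a Hopf algebra $H$ of finite dimension $N$, we prove that every simple module over the smash product $A\#H$ has length at most $N$ over $A$, and that induction takes simple $A$-modules to modules of length at most $N$. No finiteness condition on $A$ and no semisimplicity of $H$ is assumed. It follows that the $N$th power of the Jacobson radical of $A$ lies in an $H$-stable ideal contained in that radical, and that an $H$-prime algebra has at most $N$ minimal primes, whose intersection is nilpotent. The proof uses a slope estimate for finite-dimensional spaces of homomorphisms between simple modules.
\end{abstract}
\maketitle
\centerline{\bf Introduction}
\bsn
Let $H$ be a Hopf algebra of finite dimension $N$ over a field $k$, and $A$ be a unital left $H$-module algebra. Set $B:=A\#H$, see \cite{Mo}. This is a free $A$-module of rank $N$ on either side. A basic problem is whether restriction and induction between $A$ and $B$ preserve finiteness of length. It governs the relation between the radicals of the two algebras.
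\sk
If $H$ is a group algebra, the answer is given by Clifford's theorem, whose proof depends on the fact that the group elements normalize $A$. The case of graded algebras is treated in \cite{CM}. For prime ideals there are results when $H$ is pointed or semisolvable, see \cite{Ch}, \cite{MS}.
\sk
A general $H$ has too few elements normalizing $A$, and the results known to us require a finiteness condition on $A$. There is a structure theory in the semilocal, Artinian and Noetherian cases \cite{Sk1}, \cite{Sk2}, \cite{SV}, and for finite-dimensional algebras in finite tensor categories \cite{CST}. For semisimple $H$ in characteristic 0, the Jacobson radical is $H$-stable if $A$ satisfies a polynomial identity and is affine or algebraic \cite{LMS}. Its stability for arbitrary $A$ was left open there. We remove these conditions on $A$, and treat all finite-dimensional $H$.
\msn
{\bf Theorem~1.} (i) {\it Let $M$ be a simple $B$-module, and $D:=\End_B(M)$. Then
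$$\len_A\,M\les\dim_D\End_A(M)\les N,
\leqno(1)$$
and every composition factor of the $A$-module $M$ embeds in $M$. If $H$ is cosemisimple, then $M$ is a semisimple $A$-module.}
\sk\noindent
(ii) {\it Let $L$ be a simple $A$-module. Then $\len_B(B\otimes_AL)\les N$. If $H$ is semisimple, then $B\otimes_AL$ is a semisimple $B$-module.}
\ms
Here $D$ acts by composition on the target. In the case $M=A$, the second inequality of (1) was proved in \cite{BCF} assuming that $A$ has finite Goldie rank. Theorem~1 extends to crossed products and to faithfully flat Hopf-Galois extensions, see Remark~(2.2)(ii).
\sk
For an ideal $I\subset A$, let $(I:H)$ be the largest $H$-stable ideal contained in $I$. We denote the Jacobson radical by $J$, and put $J_H(A):=(J(A):H)$.
\msn
{\bf Theorem~2.} {\it We have
$$J(A)^N\subset J_H(A),\qquad J(B)^N\subset J_H(A)\#H\subset J(B).
\leqno(2)$$
If $H$ is cosemisimple, then $J(A)$ is $H$-stable. If $H$ is semisimple, then $J(B)=J_H(A)\#H$.}
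\ms
Recall that $A$ is {\it $H$-semiprime} if it has no nonzero nilpotent $H$-stable ideal. It is {\it $H$-prime} if $A\ne0$ and products of nonzero $H$-stable ideals are nonzero.
\msn
{\bf Theorem~3.} (i) {\it If $A$ is $H$-semiprime, then the $N$th powers of the prime radicals of $A$ and $B$ vanish. The prime radical of $A$ vanishes if moreover $H$ is cosemisimple, and that of $B$ vanishes if $H$ is semisimple.}
\sk\noindent
(ii) {\it If $A$ is $H$-prime, then each of $A$, $B$ has at most $N$ minimal primes. Every minimal prime $\pp$ of $A$ satisfies $(\pp:H)=0$, and every minimal prime $\qq$ of $B$ satisfies $\qq\cap A=0$.}
\ms
This is the lying-over property studied in \cite{MS}, now for every finite-dimensional $H$. The special case of (i) with $H$ semisimple is the statement asked for in \cite{CF}, see \cite{Lo} for a survey. Part (ii) implies that semiprimary $H$-prime algebras are $H$-simple. This answers a question in \cite[Section 2]{Sk3} when $H$ is finite-dimensional. The bound $N$ is attained, see Remark~(2.2)(i).
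\sk
The main tool is the choice of a subobject of maximal slope. This comes from the Harder-Narasimhan theory of quiver representations (see \cite{Ki}), and we use it in the way Petridis \cite{Pe} uses a subset of minimal growth. The passage from Theorem~2 to Theorem~3 is a variant of Amitsur's technique of direct products and polynomial rings. A passage from the Jacobson radical to the prime radical was made earlier in \cite{LMS}.
\sk
Section 1 contains the slope estimate and the finiteness properties that follow from it. The three theorems are deduced in Section 2.
\bs\bs
\vbox{
\centerline{\bf 1. Slopes of spaces of homomorphisms}
\bsn
This section shows that any simple $B$-module maps, over $A$, to a simple $B$-module whose homomorphisms to other simple modules are under control.}
\msn
{\bf 1.1.~Homomorphisms as $H$-modules.} All modules are left modules, and $\dim$ means $\dim_k$. We write $\Delta h=h_1\otimes h_2$. The antipode $S$ is bijective since $N$ is finite. In $B$ we have
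$$ha=(h_1{\cdot}a)h_2,\qquad ah=h_2(S^{-1}(h_1){\cdot}a),\qquad h{\cdot}a=h_1aS(h_2).
\leqno(1.1.1)$$
A finite-dimensional $H$-module $X$ has two duals $X^{\vee}$ and $X'$, on which $H$ acts through $S$ and $S^{-1}$ respectively. The canonical maps $k\to X\otimes X^{\vee}$ and $X\otimes X'\to k$ are $H$-linear. Put $W:=H'$, where $H$ is the left regular module.
\sk
If $M$ is a $B$-module, so is $M\otimes X$, with $A$ acting on the first factor and $H$ acting diagonally. Over $A$ it is a direct sum of $\dim X$ copies of $M$. There is an isomorphism of $B$-modules
$$B\otimes_AM\cong M\otimes H,\qquad h\otimes m\mapsto h_1m\otimes h_2,
\leqno(1.1.2)$$
with inverse $m\otimes h\mapsto h_2\otimes S^{-1}(h_1)m$.
\sk
Set $[M_1,M_2]:=\Hom_A(M_1,M_2)$. {\it We write these maps on the right of their arguments}, so that $\varphi\psi$ means $\varphi$ followed by $\psi$. The product of two sets of maps denotes the $k$-span of the compositions. For $B$-modules $M_1,M_2$, the space $[M_1,M_2]$ is an $H$-module by
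$$m(h{\cdot}\varphi):=h_2\bigl((S^{-1}(h_1)m)\varphi\bigr).
\leqno(1.1.3)$$
The antipode identities give
$$\aligned h(m\varphi)&=(h_1m)(h_2{\cdot}\varphi),\qquad(hm)\varphi=h_1\bigl(m(S(h_2){\cdot}\varphi)\bigr),\\
h{\cdot}(\varphi\psi)&=(h_1{\cdot}\varphi)(h_2{\cdot}\psi).\endaligned
\leqno(1.1.4)$$
In particular evaluation and composition are $H$-linear, and the invariants are
$$[M_1,M_2]^H=\Hom_B(M_1,M_2).$$
Letting $\lambda\otimes\varphi$ act by $m\otimes x\mapsto\lambda(x)\,m\varphi$, we get from (1.1.3) an identification of $H$-modules
$$[M_1\otimes H,M_2]=W\otimes[M_1,M_2],
\leqno(1.1.5)$$
under which $(\lambda\otimes\varphi)\psi=\lambda\otimes\varphi\psi$. The case $A=M_1=k$ shows that $(W\otimes P)^H=\Hom_H(H,P)$ for any $H$-module $P$. Hence
$$\dim\,(W\otimes P)^H=\dim P.
\leqno(1.1.6)$$
\msn
{\bf Lemma~1.1.} {\it Let $M_1,M_2$ be simple $B$-modules, and $X\subset[M_1,M_2]$ be a nonzero finite-dimensional $H$-submodule. Then $M_1$ is isomorphic to a $B$-submodule of $M_2\otimes X^{\vee}$. Moreover $PX\ne0$ for any $A$-module $T$ and any nonzero subspace $P\subset[T,M_1]$.}
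\msn
{\it Proof.} The composition $M_1\to M_1\otimes X\otimes X^{\vee}\to M_2\otimes X^{\vee}$ is $B$-linear by (1.1.4). It is nonzero, hence injective. So no nonzero element of $M_1$ is killed by all the maps in $X$, which gives the last assertion.
\msn
{\bf 1.2.~Pairs and their slopes.} Let $\K$ be the category of $H$-linear maps
$$K=(R\to W\otimes P),$$
where $R,P$ are finite-dimensional $H$-modules. A morphism consists of compatible $H$-linear maps on $R$ and on $P$. This category is abelian, with kernels and cokernels taken componentwise. For a finite-dimensional $H$-module $X$, put
$$K\otimes X:=(R\otimes X\to W\otimes P\otimes X).$$
This is exact in $K$ and in $X$.
\sk
We call $K$ a {\it pair\/} if $R\to W\otimes P$ is injective, and then write $K=(R,P)$. Subobjects of a pair are pairs, and so are its tensor products with $H$-modules. A nonzero pair has $P\ne0$, and its {\it slope\/} is
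$$\sigma(K):=\dim R/\dim P\in[0,N].
\leqno(1.2.1)$$
\msn
{\bf Lemma~1.2.} {\it Any nonzero pair $K$ contains a nonzero pair $K_0$ with $\sigma(K_0)\ges\sigma(K)$ and with the following property. For any finite-dimensional $H$-module $X$ and any quotient $(R_1\to W\otimes P_1)$ of $K_0\otimes X$ in $\K$, we have}
$$\dim R_1\ges\sigma(K_0)\dim P_1.
\leqno(1.2.2)$$
\msn
{\it Proof.} Let $V$ be the direct sum of representatives of the simple $H$-modules. It is finite-dimensional. Let $\gamma$ be the maximum of the finitely many slopes of nonzero subobjects of $K\otimes V$. Since $V$ contains the trivial module, $\gamma\ges\sigma(K)$. Define
$$\theta(R\to W\otimes P):=\dim R-\gamma\dim P.$$
This function is additive in exact sequences, and is multiplied by $\dim X$ on tensoring with $X$. For every $X$ we have
$$\theta(C)\les0\quad\hbox{for all subobjects }C\subset K\otimes X.
\leqno(1.2.3)$$
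Indeed, a composition series of $X$ induces a filtration of $C$ whose graded pieces embed in $K\otimes V$.
\sk
Choose a nonzero $C\subset K\otimes V$ with $\theta(C)=0$. The morphism
$$C\otimes V'\hookrightarrow K\otimes V\otimes V'\to K$$
is nonzero. Let $K_0$ be its image. Its source has $\theta=0$, and its kernel has $\theta\les0$ by (1.2.3). So $\theta(K_0)\ges0$. By (1.2.3) for $X=k$ we get $\theta(K_0)=0$, that is, $\sigma(K_0)=\gamma$.
\sk
Now $\theta(K_0\otimes X)=0$, and all subobjects of $K_0\otimes X$ have $\theta\les0$ by (1.2.3). Thus all its quotients have $\theta\ges0$, and this is (1.2.2).
\msn
{\bf 1.3.~Almost maximal slope.} We apply Lemma~(1.2) to spaces of homomorphisms. The idea is that composition with a space $X$ does not decrease the slope of a suitable pair, while adding the invariants increases it by 1 unless some of them are already present.
\msn
{\bf Proposition~1.3.} {\it Let $M_0$ be a simple $B$-module. There exist a simple $B$-module $M$ with $[M_0,M]\ne0$, a semisimple $B$-module $U$ of finite length, and a finite-dimensional $H$-submodule $R\subset[U,M]$ such that
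$$(RX)^H\ne0
\leqno(1.3.1)$$
for every simple $B$-module $M_1$ and every nonzero $H$-submodule $X\subset[M,M_1]$.}
\msn
{\it Proof.} Put $Y:=M_0\otimes H$. By a {\it datum\/} we mean a quadruple $(M,P,\pi,R)$ as follows:
\sk\noindent
(a) $M$ is a simple $B$-module, and $P\subset[M_0,M]$ is a nonzero finite-dimensional $H$-submodule;
\sk\noindent
(b) $\pi:Y\to U$ is a $B$-linear surjection onto a semisimple $B$-module of finite length;
\sk\noindent
(c) $R$ is an $H$-submodule of $W\otimes P\subset[Y,M]$, see (1.1.5), and every map in $R$ factors through $\pi$.
\sk\noindent
Since $\pi$ is $B$-linear and surjective, it identifies $[U,M_1]$ with an $H$-submodule of $[Y,M_1]$ for any $B$-module $M_1$. So we may regard $R$ as an $H$-submodule of $[U,M]$.
\sk
Data exist: take $M=M_0$, $P=k\,\id$, $U=0$, $R=0$. Let $\sigma^*\les N$ be the supremum of $\sigma(R,P)$ over all data, and choose a datum with
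$$\sigma:=\sigma(R,P)>\sigma^*-1.
\leqno(1.3.2)$$
Replacing $(R,P)$ by a nonzero subpair gives again a datum. So we may assume that $(R,P)$ has the property of $K_0$ in Lemma~(1.2).
\sk
Suppose that (1.3.1) fails for some $M_1$ and $X$. Passing to a nonzero cyclic submodule, we may assume $X$ finite-dimensional. By Lemma~(1.1),
$$P_1:=PX\subset[M_0,M_1]$$
is nonzero. Composition makes $(RX,P_1)$ a quotient of $(R,P)\otimes X$. Hence
$$\dim RX\ges\sigma\dim P_1.
\leqno(1.3.3)$$
Set
$$R_1:=RX+(W\otimes P_1)^H\subset W\otimes P_1.$$
The sum is direct because $(RX)^H=0$. So (1.1.6) and (1.3.3) give
$$\dim R_1\ges(\sigma+1)\dim P_1.
\leqno(1.3.4)$$
\sk
Let $f_1,\dots,f_n$ be a basis of $(W\otimes P_1)^H\subset\Hom_B(Y,M_1)$. The image $U_1$ of
$$(\pi,f_1,\dots,f_n):Y\to U\oplus M_1^n$$
is semisimple of finite length. Every map in $R_1$ factors through the surjection $\pi_1:Y\to U_1$. Thus $(M_1,P_1,\pi_1,R_1)$ is a datum. Its slope exceeds $\sigma^*$ by (1.3.2) and (1.3.4). This contradiction proves Proposition~(1.3).
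\msn
{\bf 1.4.~Finiteness properties.} For a simple $B$-module $M_1$ and any $A$-module $T$, the space $[T,M_1]$ is a right vector space over the division algebra $\End_B(M_1)$.
\msn
{\bf Corollary~1.4.} {\it Let $M$ be as in Proposition~$(1.3)$.}
\sk\noindent
(i) {\it Up to isomorphism there are only finitely many simple $B$-modules $M_1$ with $[M,M_1]\ne0$.}
\sk\noindent
(ii) {\it For such an $M_1$ and any nonzero $H$-submodule $X\subset[M,M_1]$, we have $\id_{M_1}\in[M_1,M]\,X$.}
\sk\noindent
(iii) {\it For such an $M_1$, the space $[M,M_1]$ has finite dimension over $D_1:=\End_B(M_1)$.}
\msn
{\it Proof.} A nonzero $f\in(RX)^H$ is a $B$-linear surjection $U\to M_1$. So $M_1$ is one of the finitely many constituents of $U$, and (i) follows. Since $U$ is semisimple, $f$ has a section $s$. Then $\id_{M_1}=sf\in(sR)X$, which gives (ii).
\sk
For (iii), note that $F:=\Hom_B(U,M_1)$ is a finite-dimensional $D_1$-subspace of $[U,M_1]$. Choose a $D_1$-linear retraction $\tau:[U,M_1]\to F$, and consider
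$$[M,M_1]\to\Hom_k(R\otimes H,F),\qquad x\mapsto\bigl(r\otimes h\mapsto\tau(r\,(h{\cdot}x))\bigr).
\leqno(1.4.1)$$
This map is $D_1$-linear, because $h{\cdot}(x\delta)=(h{\cdot}x)\delta$ for $\delta\in D_1$. Its target has finite dimension over $D_1$. If $x$ is in its kernel, then $X:=H{\cdot}x$ satisfies $\tau(RX)=0$. As $\tau$ is the identity on $F=[U,M_1]^H$, we get $(RX)^H=0$. So $x=0$ by (1.3.1). Thus (1.4.1) is injective, and (iii) follows.
\bs\bs
\vbox{
\centerline{\bf 2. Proofs of the main theorems}
\bsn
We first derive a splitting property from Corollary~(1.4), and then prove Theorems 1, 2 and 3 in turn.}
\msn
{\bf 2.1.~Splitting over $A$.} A simple $B$-module is finitely generated over $A$, since $B$ is. The following shows that its finite powers behave like semisimple modules as far as $B$-submodules are concerned.
\msn
{\bf Proposition~2.1.} {\it Let $M_0$ be a simple $B$-module. Let $Z$ be a $B$-module which is isomorphic, over $A$, to a direct summand of a finite power of $M_0$. Then $Z$ has finite length over $B$, and every $B$-submodule of $Z$ is a direct summand over $A$.}
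\msn
{\it Proof.} Take $M$ as in Proposition~(1.3). Let $\ZZ$ be the class of $B$-modules which are, over $A$, direct summands of finite powers of $M$. We first prove the conclusion for $Z\in\ZZ$.
\sk
Let $Z_1\subset Z$ be a maximal $B$-submodule, and $f:Z\to M_1:=Z/Z_1$ be the projection. Since $Z$ is a quotient of a power of $M$ over $A$, the space $X:=[M,Z]\,f$ is nonzero. It is an $H$-submodule of $[M,M_1]$, as $f$ is $B$-linear. By Corollary~(1.4)(ii),
$$\id_{M_1}\in[M_1,M]\,[M,Z]\,f\subset[M_1,Z]\,f.$$
So $f$ has an $A$-linear section, and
$$Z\cong Z_1\oplus M_1\ \hbox{ over }A,\qquad Z_1\in\ZZ.
\leqno(2.1.1)$$
\sk
Put
$$\nu(Z):=\sum_{M_2}\dim_{\End_B(M_2)}[Z,M_2],$$
where $M_2$ runs over the finitely many simple modules in Corollary~(1.4)(i). This number is finite on $\ZZ$ by Corollary~(1.4)(iii). It depends only on the $A$-module structure, and is additive on direct sums. The module $M_1$ in (2.1.1) is among the $M_2$, so that $\nu(Z_1)<\nu(Z)$.
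\sk
A nonzero member of $\ZZ$ is finitely generated, and hence has a maximal $B$-submodule. By induction on $\nu$, every $Z\in\ZZ$ therefore has finite length. Any $B$-submodule of $Z$ is then reached by passing finitely many times to a maximal submodule. So it is a direct summand over $A$ by (2.1.1).
\sk
Finally, $[M_0,M]$ contains a nonzero finite-dimensional $H$-submodule $X$. By Lemma~(1.1), $M_0$ is a $B$-submodule of $M\otimes X^{\vee}\in\ZZ$. What we have just proved gives $M_0\in\ZZ$. Hence every $Z$ as in the statement belongs to $\ZZ$, and Proposition~(2.1) is proved.
\msn
{\bf 2.2.~Proof of Theorem~1.} Let $M$ be any simple $B$-module, and $Y:=B\otimes_AM$. By (1.1.2) we have $Y\cong M^N$ over $A$. So $Y$ has finite length over $B$ by Proposition~(2.1). The functor $B\otimes_A-$ is exact and faithful, since $B$ is a free right $A$-module. It follows that $\ell:=\len_AM$ is finite.
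\sk
We have $\End_A(M)\cong\Hom_B(Y,M)$ as right $D$-spaces. Any $n$ linearly independent elements of the latter define a surjection $Y\to M^n$. Comparing lengths over $A$, we get $n\ell\les N\ell$. Thus
$$\dim_D\End_A(M)\les N.
\leqno(2.2.1)$$
\sk
Let $T$ be a subquotient of the $A$-module $M$. Then $B\otimes_AT$ is a subquotient of the $B$-module $Y$. By Proposition~(2.1), applied to $Y$ and to its $B$-submodules, it is a direct summand of $M^N$ over $A$. Since $T=1\otimes T\subset B\otimes_AT$, we see that $T$ embeds in $M^N$. In particular, every composition factor of $M$ embeds in $M$.
\sk
Let $T_1\subset T$ be an $A$-submodule. Proposition~(2.1) for $Z=B\otimes_AT$ provides an $A$-linear retraction
$$\rho:B\otimes_AT\to B\otimes_AT_1.
\leqno(2.2.2)$$
An $A$-linear map $T_1\to M$ extends to a $B$-linear map $B\otimes_AT_1\to M$. Composing the latter with $\rho$ and restricting to $1\otimes T$, we obtain:
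$$\hbox{every $A$-linear map $T_1\to M$ extends to $T$.}
\leqno(2.2.3)$$
\sk
Take a composition series $0=F_0\subset\dots\subset F_{\ell}=M$ over $A$. The spaces $E_i:=[M/F_i,M]$ form a decreasing chain of right $D$-subspaces of $\End_A(M)$. By (2.2.3), an embedding $F_i/F_{i-1}\to M$ extends to an element of $E_{i-1}$, which does not lie in $E_i$. So the chain is strictly decreasing. Together with (2.2.1) this gives (1).
\sk
Assume $H$ cosemisimple. There is $\lambda\in H^*$ with $\lambda(1)=1$ and $h_1\lambda(h_2)=\lambda(h)1$ for all $h$, see \cite[Theorem 2.4.6]{Mo}. Then $p(ah):=\lambda(h)a$ defines an $A$-bimodule retraction $p:B\to A$. For an $A$-submodule $T_1\subset M$, take $\rho$ as in (2.2.2) with $T=M$. The composition
$$M\hookrightarrow B\otimes_AM\buildrel\rho\over\longrightarrow B\otimes_AT_1\buildrel{p\otimes1}\over\longrightarrow T_1$$
is a retraction onto $T_1$. So $M$ is semisimple over $A$, and (i) is proved.
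\sk
For (ii), recall that $B$ is an $H^*$-module algebra by $\lambda{\cdot}(ah)=ah_1\lambda(h_2)$. By the duality theorem, the natural action on $B$ gives an isomorphism
$$B\#H^*\cong\End(B_A)\cong{\rm Mat}_N(A),
\leqno(2.2.4)$$
see \cite[Sections 8.3 and 9.4]{Mo}. So $B\otimes_AL$ is a simple $B\#H^*$-module by Morita equivalence. Now apply (i) to the $H^*$-module algebra $B$, noting that $H^*$ is cosemisimple if and only if $H$ is semisimple. Theorem~1 is thus established.
\msn
{\bf Remarks~2.2} (i). Let a group $G$ of order $N$ act by translations on the algebra $A=k^G$ of functions on $G$. Then $A$ is a simple $B$-module of length $N$ over $A$, and $A$ is an $H$-prime algebra with $N$ minimal primes. Next let $k$ have characteristic $p$, and let $H=k[\partial]/(\partial^p)$ act by differentiation on $A=k[x]/(x^p)$. Then $N=p$, the algebra $A$ is $H$-simple, and $J(A)^{N-1}\ne0$. So the bound $N$ cannot be lowered in any of the three theorems.
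\ms
(ii) Suppose that $A$ is a faithfully flat $H^*$-Galois extension of $C:=A^H$. Then $A$ is a progenerator over $C$, we have $B\cong\End(A_C)$, and $A\otimes_CA\cong B$ as $(B,A)$-bimodules, see \cite[Section 8.3]{Mo}. So $A\otimes_C-$ is an equivalence from $C$-modules to $B$-modules, and it takes an $A$-module $L$ to $B\otimes_AL$. By Theorem~1, both induction from $C$ to $A$ and restriction from $A$ to $C$ take simple modules to modules of length at most $N$. This applies in particular to crossed products.
\msn
{\bf 2.3.~Proof of Theorem~2.} By (1.1.1), the intersection of $A$ with any ideal of $B$ is $H$-stable. We first recall why
$$J(B)\cap A=J_H(A).
\leqno(2.3.1)$$
A simple $A$-module $L$ embeds in any simple quotient of the cyclic $B$-module $B\otimes_AL$. This gives the inclusion $\subset$. Conversely, for a simple $B$-module $M$, the $B$-submodule $J_H(A)M$ is proper by Nakayama's lemma over $A$. So it vanishes, and (2.3.1) holds.
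\sk
By Theorem~1(i), the ideal $J(A)^N$ kills every simple $B$-module, and $J(A)$ itself does so if $H$ is cosemisimple. In view of (2.3.1), this proves the assertions about $J(A)$.
\sk
An $H^*$-stable ideal $\aaa$ of $B$ is a Hopf submodule of $A\otimes H$. By the fundamental theorem of Hopf modules \cite[Theorem 1.9.4]{Mo}, we have
$$\aaa=(\aaa\cap A)\#H.
\leqno(2.3.2)$$
Conversely, $I\#H$ is an $H^*$-stable ideal of $B$ for any $H$-stable ideal $I\subset A$. Together with (2.3.1) this shows that $(J(B):H^*)=J_H(A)\#H$. The assertions about $J(B)$ now follow from those about $J(A)$, applied to the $H^*$-module algebra $B$.
\msn
{\bf 2.4.~Proof of Theorem~3.} By (2.3.2), the algebra $B$ is $H^*$-semiprime or $H^*$-prime whenever $A$ is $H$-semiprime or $H$-prime respectively. Moreover $(\qq:H^*)=(\qq\cap A)\#H$ for any ideal $\qq\subset B$. So it suffices to prove the assertions about $A$. Set
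$$\At:=\Bigl(\,\prod_{n\ges1}{\rm Mat}_n(A)\Bigr)[x],\qquad\It:=\Bigl(\,\prod_{n\ges1}{\rm Mat}_n(I)\Bigr)[x]$$
for an ideal $I\subset A$, where $x$ is a central variable. Then $\At$ is an $H$-module algebra, with $H$ acting on the matrix entries and trivially on $x$. It contains $A$ as the scalar matrices. We have
$$I\subset\It,\qquad\It_1\It_2\subset\widetilde{I_1I_2}.
\leqno(2.4.1)$$
In particular $\It$ is nilpotent if $I$ is.
\sk
Assume $A$ is $H$-semiprime, and let $I$ be a nilpotent ideal. Then $\It\subset J(\At)$. By Theorem~1(i), $I^N$ kills every simple $\At\#H$-module, and so does $I$ if $H$ is cosemisimple. By Lemma~(2.4) below we get $I^N=0$, and $I=0$ in the cosemisimple case. The sum $\nn$ of all nilpotent ideals therefore satisfies $\nn^N=0$, and vanishes in the cosemisimple case. Since $A/\nn$ is semiprime, $\nn$ is the prime radical. This proves (i).
\sk
Assume now that $A$ is $H$-prime. For nonzero $y_0,\dots,y_m\in A$, there is a simple $\At\#H$-module $M$ with
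$$y_iM\ne0\quad\hbox{for all }i.
\leqno(2.4.2)$$
Indeed, the product of the $H$-stable ideals $A(H{\cdot}y_i)A$ is nonzero. By Lemma~(2.4) it does not kill some simple module $M$. The annihilator of $M$ in $A$ is an $H$-stable ideal, and hence contains none of the $y_i$.
\sk
We use two observations about the at most $N$ composition factors of such an $M$ over $\At$.
\sk\noindent
(a) If $yM\ne0$ for some $y\in I^N$, then $\It$ acts nontrivially on some composition factor.
\sk\noindent
(b) If $\It_1$ and $\It_2$ act nontrivially on the same composition factor $L$, then $\It_1\It_2L=L$. So $I_1I_2$ is not nilpotent, by (2.4.1).
\sk
Let $I_0,\dots,I_N$ be non-nilpotent ideals of $A$, and apply (2.4.2) to nonzero elements $y_i\in I_i^N$. By (a), (b) and the pigeonhole principle, $I_iI_j$ is not nilpotent for some $i\ne j$. Thus, in the semiprime ring $A/\nn$, a family of nonzero ideals with pairwise zero products has at most $N$ members.
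\sk
Choose such a family $\aaa_1,\dots,\aaa_m$ with $m$ maximal, and let $\pp_i$ be the annihilator of $\aaa_i$. (Left and right annihilators of an ideal agree in a semiprime ring.) Each $\pp_i$ is prime. Otherwise there would be ideals $\bbb_1,\bbb_2$ with $\bbb_1\bbb_2\aaa_i=0$ and with $\bbb_1\aaa_i$, $\bbb_2\aaa_i$ nonzero, and these two products could replace $\aaa_i$ in the family. We also have $\bigcap_i\pp_i=0$, since otherwise this intersection could be added to the family. So every minimal prime of $A/\nn$ is one of the $\pp_i$. Hence $A$ has at most $N$ minimal primes.
\sk
Let $\pp$ be a minimal prime of $A$. It is the inverse image of some $\pp_i$. The inverse image $I$ of $\aaa_i$ is not nilpotent, whereas $\pp I$ is. Suppose that $I_1:=(\pp:H)$ is nonzero. Take $M$ as in (2.4.2) for nonzero elements $y_0\in I^N$ and $y_1\in I_1$. Since $\It_1$ is $H$-stable, the elements of $M$ killed by it form an $\At\#H$-submodule, by (1.1.1). This submodule is proper, hence zero. All composition factors of $M$ over $\At$ embed in $M$ by Theorem~1(i). So $\It_1$ acts nontrivially on each of them. By (a) and (b), the ideal $I_1I\subset\pp I$ is not nilpotent, a contradiction. This proves (ii), and completes the argument for Theorem~3.
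\msn
{\bf Lemma~2.4.} {\it If $A$ is $H$-semiprime and $0\ne y\in A$, then $yM\ne0$ for some simple $\At\#H$-module $M$.}
\msn
{\it Proof.} Suppose not. By (2.3.1) for $\At$, the finite-dimensional space $V:=H{\cdot}y$ is contained in $J(\At)$. Fix a basis of $V$. The ideal $AVA$ is nonzero and $H$-stable, so it is not nilpotent. For each $n\ges1$ we can therefore find basis elements $v_{n,i}\in V$ and elements $a_{n,i}\in A$ with
$$v_{n,1}a_{n,1}\cdots v_{n,n}a_{n,n}\ne0.$$
Using the matrix units $e_{i,j}$, put $u_1:=0$ and
$$u_{n+1}:=\sum_{i=1}^nv_{n,i}a_{n,i}\,e_{i,i+1}\in{\rm Mat}_{n+1}(A).$$
Then $(u_{n+1})^n\ne0$, so that $u:=(u_n)_{n\ges1}$ is not nilpotent. On the other hand, the basis of $V$ is finite, and hence $u\in V\At\subset J(\At)$. So $1-ux$ is invertible in the polynomial ring $\At$. Its inverse must be the power series $\sum_iu^ix^i$, which forces $u$ to be nilpotent. This is a contradiction.
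\msn
{\bf Remarks~2.4} (i). If every prime ideal of an $H$-prime algebra $A$ is maximal, for instance if $A$ is semiprimary, then $A$ is $H$-simple. Indeed, a proper $H$-stable ideal lies in a maximal ideal $\pp$. This is a minimal prime, so that $(\pp:H)=0$ by Theorem~3(ii).
\ms
(ii) We do not prove the converse of the last assertion of Theorem~3(ii), that a prime $\pp$ with $(\pp:H)=0$ is minimal. This is an incomparability property in the sense of \cite{MS}.

\end{document}
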